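# One can hear the shape of almost every polygon, and of every polygon up to finitely many choices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that only finitely many polygonal domains can share a Dirichlet or Neumann spectrum. Nothing is assumed about convexity, topology or the number of vertices, and the same holds for flat surfaces with conical singularities. We also prove that almost every $n$-gon is determined by its spectrum among all polygonal domains. The proofs use a trace formula with an exact term for each diffractive orbit. After these terms are continued analytically to another sheet, the dominant ones have the same sign and cannot cancel.

## 1. Introduction

Gordon, Webb and Wolpert [GWW] answered Kac's question [Ka] with two noncongruent isospectral polygons. Aldana and Rowlett [AR, Concluding remarks] ask how many polygonal domains can be isospectral to a given one. They also ask whether the compactness theorems of Osgood, Phillips and Sarnak (see [OPS]) extend to domains with corners, and how large isospectral sets of conical surfaces can be.

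**Previous results.** The spectrum distinguishes triangles from each other [Du, GM]. The same is true of parallelograms [LR] and of non-obtuse trapezoids [HLR]. The regular $n$-gon is determined among $n$-gons [LR], and there are related results for semi-regular polygons [EG]. To my knowledge, neither finiteness nor generic determination was known even for quadrilaterals. For hyperbolic surfaces, these two properties are theorems of McKean [Mc] and Wolpert [Wo].

The main obstacle is cancellation. Leading contributions of diffractive orbits to the wave trace are computed in [BPS, Hi, FW, FHH], but they have both signs, and different orbits may have the same length.

**New results.** A *polyhedral surface* is a compact connected orientable surface, possibly with boundary, glued from finitely many Euclidean triangles. Polygonal domains, with or without holes, are examples. Throughout we fix either the Dirichlet or the Neumann condition, and use the Laplacian with form domain $H^1_0$ or $H^1$.

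**Theorem A.** *Every set of mutually isospectral polyhedral surfaces is finite up to isometry. In particular, a polygonal domain is isospectral to only finitely many others, and it has no nontrivial continuous isospectral deformation through polygonal domains.*

Let $\mathcal P_n\subset\mathbb R^{2n}$ be the open set of positively oriented simple $n$-gons, with straight angles allowed.

**Theorem B.** *For every $n\ge3$ there is an open dense subset of $\mathcal P_n$ of full measure with the following property. If $P$ belongs to it, then every polygonal domain isospectral to $P$, with any number of sides and holes, is congruent to $P$.*

By [GWW], the exceptional set in Theorem B cannot be removed in general.

Both theorems come from a statement about lengths. Let $S$ be the double of $P$ along its boundary, or $S=P$ if $P$ is closed. A cone point of $S$ is *diffractive* if its angle is not of the form $2\pi/m$, $m\in\mathbb N$. Let $V$ be the set of diffractive points. Near any other cone point, $S$ is a disc modulo a finite rotation group, and geodesics continue uniquely through that point.

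A *segment* is an oriented geodesic of positive length with no point of $V$ in its interior. A *saddle connection* is a segment with both ends in $V$. Let $\Lambda(P)$ be the set of lengths of saddle connections, and put $\ell_{\min}=\min\Lambda(P)$. For a polygon, $\Lambda(P)$ consists of the lengths of billiard paths between corners whose angles are not of the form $\pi/m$.

**Theorem C.** *Let $P$ and $Q$ be isospectral polyhedral surfaces, and let $\ell\in\Lambda(Q)$. Then $2\ell$ is a sum of elements of $\Lambda(Q)\cap(0,\ell)$, or a sum of elements of $\Lambda(P)\cap(0,\ell]$, with repetitions allowed. Consequently:*

1. *If $\ell$ is the $j$-th smallest element of $\Lambda(Q)$, then $2^j\ell$ is a sum of elements of $\Lambda(P)\cap(0,\ell]$.*
2. *For every $r$, the $\mathbb Q$-span of $\Lambda\cap(0,r]$ is a spectral invariant. When $\Lambda\ne\emptyset$, so are $\ell_{\min}$ and $\Lambda\cap(0,\frac32\ell_{\min})$.*

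**Method and credits.** We start from a multiple-diffraction series for the Green function of $\Delta+\kappa^2$, built from the Sommerfeld–Carslaw kernel [Ca]. Such series are due to Šťovíček [St] and Hannay–Thain [HT], and we prove the version we need. We integrate it over the diagonal and obtain one cyclic integral for each closed diffractive orbit. These integrals resemble those in [MTW]. The sum of the terms of a given length is a spectral invariant. On the ray $\arg\kappa=3\pi/2$ this sum has a positivity property, which gives Theorem C.

## 2. Geometry

Let $\Gamma=\{1,\iota\}$, where $\iota$ is the reflection of the double, or $\Gamma=\{1\}$ if $P$ is closed. Put $\epsilon_1=1$. Put $\epsilon_\iota=-1$ for the Dirichlet condition and $\epsilon_\iota=1$ for the Neumann condition. We use the standard expansion [BS, Ko]

$$\operatorname{Tr}e^{-t\Delta_P}=\frac{|P|}{4\pi t}+\frac{\epsilon_\iota|\partial P|}{8\sqrt{\pi t}}+a_0(P)+h(t),\qquad a_0(P)=\frac1{12|\Gamma|}\sum\Big(\frac{2\pi}\alpha-\frac\alpha{2\pi}\Big).\tag{1}$$

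The sum is over the cone angles of $S$, and $h(t)=O(e^{-c/t})$ as $t\to0$.

Suppose $V\neq\emptyset$. The orbifold fundamental group $\Pi$ of $S\setminus V$ is a free product of cyclic groups. Let $M$ be the least common multiple of the orders of its finite factors. The kernel of $\Pi\to\Pi^{ab}/M\Pi^{ab}$ is characteristic, torsion-free and of finite index. Completing the corresponding cover gives a closed polyhedral surface $X$, smooth outside the preimage $\tilde V$ of $V$. We have $P=X/H$ for a finite isometry group $H$ preserving $\tilde V$.

Segments of $S$ are the projections of geodesics of $X$ whose interiors avoid $\tilde V$. Thus $\Lambda(P)$ is nonempty and discrete. The open balls of radius $\ell_{\min}/2$ about $\tilde V$ are disjoint standard cones, and hence so are those about $V$.

**Lemma 1.** *Given $\delta,A>0$, there are constants $R,N,C,c>0$ and a finite set of linear forms with the following properties. Suppose $V\ne\emptyset$, $\ell_{\min}\ge\delta$, $|P|\le A$ and $a_0(P)\le A$.*

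*(a) $P$ is glued from at most $N$ triangles whose sides and angles are at least $c$. Each squared side length is the value of one of the forms at squares of elements of $\Lambda(P)\cap(0,R]$.*

*(b) At most $Ce^{Cr}$ segments of length at most $r$ join any two given points, and $\#(\Lambda(P)\cap(0,R])\le N$.*

*Proof.* The disjoint balls give $\sum_V\alpha\le 8|S|/\delta^2$. By (1), the sum $\sum_V2\pi/\alpha+\sum(m-1/m)$ is bounded, where $2\pi/m$ runs over the other cone angles. So the number of cone points is bounded, and their angles are bounded above and below. Gauss–Bonnet bounds the genus. Hence the degree and the area of $X$ are bounded.

Next we bound $\rho=\operatorname{dist}(x,\tilde V)$ for $x\in X$. Let $v\in\tilde V$ be nearest to $x$, and develop with $v$ at the origin. Fix $\beta\in(0,\pi/2)$ smaller than the lower bound for the cone angles. Choose $q$ with $|q|=\delta/2$, at angle $\beta$ from $x$. Write $B_p=\{z:|z|^2<2z\cdot p\}$ for the disc with centre $p$ and radius $|p|$.

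The discs $B_x$ and $B_q$ are immersed in $X\setminus\tilde V$, and $B_p\subset B_x\cup B_q$ for every $p$ in the triangle $vqx$. So $[p,v]$ is a shortest path from $p$ to $\tilde V$. Such paths cannot cross, so the interior of the triangle is embedded. Therefore $\frac14\delta\rho\sin\beta\le|X|$, which gives a uniform bound $\rho\le R/2$.

Take the canonical Delaunay decomposition of $(X,\tilde V)$ [MS, BoS]. Its cells are convex polygons inscribed in circles of radius at most $R/2$. Their sides and diagonals are saddle connections, so they have length at least $\delta$. Such polygons form a compact family of nondegenerate shapes.

Subdivide each cell using the midpoints of its sides and the centroid of its vertices. This subdivision is $H$-invariant, and only the identity preserves one of its triangles. It therefore descends to $P$. Squared distances between barycentres are rational linear combinations of squared distances between vertices. This proves (a).

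In such a triangulation, a geodesic of length at most $r$ crosses $O(r+1)$ edges. It is determined by its endpoints and the sequence of edges crossed. This proves (b), after enlarging $N$. ∎

## 3. The Green function

In this section $V\ne\emptyset$. A *chain* is a sequence of segments, called *legs*, in which consecutive legs meet at points of $V$, called *junctions*. The length of a chain $c$ is denoted $L_c$.

At a junction of cone angle $\alpha$, the *angle* $\varphi\in\mathbb R/\alpha\mathbb Z$ is measured counterclockwise from the reversed incoming leg to the outgoing leg. The chain is straight on its right side if $\varphi\equiv\pi$, and on its left side if $\varphi\equiv-\pi$. These cases are distinct, because $2\pi\notin\alpha\mathbb Z$.

### 3.1 Kernels and cyclic integrals

Put

$$D_\alpha(z)=\frac1{2\alpha}\Big(\cot\frac{\pi(z-\pi)}\alpha-\cot\frac{\pi(z+\pi)}\alpha\Big),\qquad B(z)=\frac1{2\sin(z/2)},\qquad E_\ell(y)=e^{-\kappa\ell\cosh y}.$$

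The function $D_\alpha$ is even. Its poles are at $\pm\pi+\alpha\mathbb Z$, with residues $\pm1/2\pi$.

For $q=D_\alpha$ or $q=B$, convolution with $q(\varphi+iy)$ has Fourier multiplier $m_\varphi(\xi)=\int q(\varphi+iy)e^{-iy\xi}dy$. Let $a<b$ be consecutive poles. Shifting the contour gives, uniformly for $a<\varphi<b$,

$$m_\varphi(\xi)=2\pi(\operatorname{Res}_aq)\,e^{(\varphi-a)\xi}\mathbf 1_{\xi<0}-2\pi(\operatorname{Res}_bq)\,e^{-(b-\varphi)\xi}\mathbf 1_{\xi>0}+O(e^{-c|\xi|}).\tag2$$

It also gives $m_{\varphi+\delta}=e^{\delta\xi}m_\varphi$ within $(a,b)$, and $m_{a+0}-m_{a-0}=2\pi\operatorname{Res}_aq$. So these convolution operators are uniformly bounded on $L^2(\mathbb R)$ and have strong one-sided limits at the poles.

For $D_\alpha$, call $\pi+0$ and $-\pi-0$ the *shadow* sides, and call the opposite sides *lit*. **At a junction with angle $\pm\pi$ we always use the shadow limit.** If this limit is $m$, the lit limit is $m-1$.

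For Schwartz functions $f_j$ and $s=\pm1$, consider the *cyclic integral*

$$\int_{\mathbb R^k}\prod_{j=1}^kf_j(y_j)\,q_j\big(\varphi_j+i(y_{j+1}-y_j)\big)\,dy=\frac1{(2\pi)^k}\int_{\mathbb R^k}\prod_{j=1}^km_j(\xi_j)\,\hat f_j(\xi_j-\xi_{j-1})\,d\xi,\tag3$$

where $y_{k+1}=sy_1$ and $\xi_0=s\xi_k$. When some $m_j$ are one-sided limits or constants, we take the right side as the definition. For $s=-1$ it converges absolutely, since the differences $\xi_j-\xi_{j-1}$ are coordinates.

For $s=1$, choose a base index $j_0$ and write $\xi_j=\xi+\eta_j$ with $\eta_{j_0}=0$. The product $\prod m_j(\xi+\eta_j)$ has limits $\mu_\pm$ as $\xi\to\pm\infty$. Interpret its $\xi$-integral as the finite part

$$\lim_{\rho\to\infty}\Big(\int_{-\rho}^\rho\prod_j m_j(\xi+\eta_j)\,d\xi-\rho(\mu_++\mu_-)\Big).$$

This is $O(1+|\eta|)$, so the remaining integral converges. The following properties are immediate.

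**(I1)** The integral is multilinear in the $m_j$, and agrees with the ordinary integral when that converges absolutely. Changing the base index changes the finite part by a linear function of $\eta$. So the base index is irrelevant if $\prod f_j(y_j)$ is even under $y\mapsto-y$. The same holds for an even sum of such products. A factor $m_j=1$ with $j\neq j_0$ merges the two adjacent functions into their product.

**(I2)** For the entire functions $f_j$ used below, small imaginary shifts of the $y_j$ do not change the integral, provided no angle crosses a pole. An angle at a pole may stay there or move to its prescribed side. Indeed, the exponential factors produced on the right of (3) cancel.

**(I3)** Put $\|f\|_*=\|f\|_{L^1}+\|f\|_{H^2}$. The integral is bounded by $C\prod\|f_j\|_*$. This bound is uniform, and dominated convergence applies, for any bounded family of multipliers if $s=-1$. The same is true for $s=1$ if the family satisfies

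$$\Big|\prod_j m_j(\xi_j)\Big|\le C\exp\big(-c\operatorname{dist}(0,[\min_j\xi_j,\max_j\xi_j])\big).\tag4$$

### 3.2 Crossing a shadow boundary

Call a point *regular* if it is not a cone point. Let $c_0$ be a chain with regular endpoints and junctions $v_1,\dots,v_k$. Move the endpoints slightly. A chain between the new endpoints is *near* $c_0$ if it is close to $c_0$ as a parametrized curve. It has junctions at some of the $v_j$ and skips the others. Every chain of bounded length between the new endpoints is near exactly one chain between the old endpoints, unless it shrinks to a point.

Introduce variables $X_1,\dots,X_k$. For $c$ near $c_0$, put

- $M_j(c)=1$ if $c$ skips $v_j$;
- $M_j(c)=X_j-1$ if the angle of $c_0$ at $v_j$ is $\pm\pi$ and the angle of $c$ is strictly on the lit side;
- $M_j(c)=X_j$ otherwise.

Thus, if $X_j$ stands for the multiplier of $c_0$ at $v_j$, then $M_j(c)$ is the limiting multiplier of $c$.

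**Lemma 2.** $\displaystyle\sum_{c\text{ near }c_0}\prod_jM_j(c)=X_1\cdots X_k$.

*Proof.* First move only the terminal point, say to the left of the last leg. Let $v_{r+1},\dots,v_k$ be the maximal terminal string of junctions with angle $-\pi$, and let $v_0$ be the initial point. The nearby chains follow $c_0$ up to some $v_j$ with $r\le j\le k$, and then go straight to the new endpoint.

The angle at $v_j$ increases. For $j>r$ it becomes lit. For $j=r$ it either moves to the shadow side or is not near a pole. The sum is therefore

$$X_1\cdots X_r+\sum_{j>r}X_1\cdots X_{j-1}(X_j-1)=X_1\cdots X_k.$$

Moving to the right, or moving the initial point, is symmetric. Moving along the leg changes nothing.

Now let both endpoints range over small discs. Apply the case just proved to each nearby chain $c$, with $M_j(c)$ in place of $X_j$. This shows that the sum is locally constant in each endpoint separately. Hence it is constant. ∎

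### 3.3 The series

For a chain $c$ with legs of lengths $\ell_0,\dots,\ell_k$, put

$$\Phi_c=\frac1{4\pi}\int_{\mathbb R^{k+1}}\prod_{j=0}^kE_{\ell_j}(y_j)\prod_{j=1}^kD_{\alpha_j}\big(\varphi_j+i(y_j-y_{j-1})\big)\,dy.\tag5$$

For $k=0$ this is $K_0(\kappa\ell_0)/2\pi$. For $k\ge1$ it means $\frac1{4\pi}\int E_{\ell_k}T_kE_{\ell_{k-1}}\cdots T_1E_{\ell_0}$, where $T_j$ is the convolution operator at the $j$-th junction. Hence, for $\kappa\geq1$,

$$|\Phi_c|\le C^{k+1}e^{-\kappa L_c}\big(1+\log^+\ell_0^{-1}\big)^{1/2}\big(1+\log^+\ell_k^{-1}\big)^{1/2}.\tag6$$

By Lemma 1(b), for large $\kappa_0$ the sum $\sum_cC^{k(c)}e^{-\kappa_0L_c}$ over chains with given endpoints is bounded, uniformly in the endpoints.

Write $\mathbf e(\zeta)=(\cos\zeta,\sin\zeta)$ and $\mathbf n(\zeta)=(-\sin\zeta,\cos\zeta)$. Suppose the last leg runs from $v$ to $x$ in direction $\theta$, and put $\zeta=\theta+iy_k$. In the variable $\zeta$, the integrand of (5) depends on $x$ only through $e^{-\kappa(x-v)\cdot\mathbf e(\zeta)}$. When the last angle is not a pole, the contour can be held fixed as $x$ varies. So $\nabla_x$ inserts the factor $-\kappa\mathbf e(\zeta)$, and $(\Delta_x+\kappa^2)\Phi_c=0$.

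Fix a smooth function $\chi$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$.

**Lemma 3.** *For large $\kappa$ and distinct regular points $x',x$, the Green function of $\Delta_S+\kappa^2$ is $G(x,x')=\sum_c\Phi_c$, summed over the chains from $x'$ to $x$.*

*Proof.* Fix $x'$. The finite sum $U_R(x)=\sum_c\chi(L_c-R)\Phi_c$ is piecewise smooth. By Lemma 2 and strong convergence of the operators, $U_R$ and its gradient are continuous away from $x'$ and the cone points. They are also continuous at $x'$ once the shortest direct term is removed.

So, away from the cone points, $(\Delta+\kappa^2)U_R-\delta_{x'}$ consists only of terms containing derivatives of $\chi$. These tend to zero locally uniformly as $R\to\infty$, by (6) and its analogue for gradients. Thus $\sum\Phi_c-G(\cdot,x')$ solves the homogeneous equation away from the cone points.

By (6), this difference is $o(\log(1/r))$ at distance $r$ from a cone point. The maximum principle, with barriers $\varepsilon\sum_vG(\cdot,v)$ summed over the cone points, shows that it vanishes. ∎

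## 4. The trace formula

Let $g\in\Gamma$. Put $s=1$ if $g=1$, and $s=-1$ if $g=\iota$. A *closed $g$-chain* is an ordered tuple $c=(\sigma_1,\dots,\sigma_k)$ of saddle connections such that $\sigma_1,\dots,\sigma_k,g\sigma_1$ is a chain. Let $\ell_j=|\sigma_j|$ and $L_c=\sum\ell_j$, and let $\varphi_j$ be the angle at the end of $\sigma_j$.

Define $I_c(\kappa)$ to be (3) with $f_j=E_{\ell_j}$ and $q_j=D_{\alpha_j}$. It is unchanged by the rotation $c\mapsto(\sigma_2,\dots,\sigma_k,g\sigma_1)$. This follows from (I1), because $D_\alpha$ and $E_\ell$ are even and $\iota$ reverses angles.

With $h$ as in (1), define the spectral invariant

$$Z(\kappa)=\int_0^\infty e^{-\kappa^2t}h(t)\,\frac{dt}t.$$

**Proposition 4.** *There are constants $A_L,A_L'$ such that the functions*

$$Z_L(\kappa)=A_L\,\kappa K_1(\kappa L)+A'_L\,e^{-\kappa L}+\frac1{|\Gamma|}\sum_{g\in\Gamma}\epsilon_g\sum_{\substack{c\text{ closed }g\text{-chain}\\ L_c=L}}\frac{I_c(\kappa)}{k(c)}\qquad(L>0)\tag7$$

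*vanish for all but finitely many $L$ in each bounded interval. For every $R$,*

$$Z(\kappa)=\sum_{L\le R}Z_L(\kappa)+O(\kappa^Ce^{-R\kappa})\qquad(\kappa\to+\infty),$$

*with constants depending on $P$ and $R$.*

*Proof.* If $V=\emptyset$, then $P$ is the quotient of the plane by a crystallographic group, and we use the method of images. Translations of length $L$ contribute positive multiples of $t^{-1}e^{-L^2/4t}$ to $h$. Glide reflections contribute multiples of $t^{-1/2}e^{-L^2/4t}$. These give the first two terms of (7). In this case $A_L>0$ exactly when $L$ is the length of a translation in the group.

Now assume $V\ne\emptyset$.

**Step 1: reduction to finitely many chains.** Locality and scaling give $\int_S|H(t,x,x)-1/4\pi t|\,dx=O(1)$ for the heat kernel $H$ of $S$. By Fubini's theorem and Lemma 3,

$$\int_0^\infty e^{-\kappa^2t}\Big(\operatorname{Tr}e^{-t\Delta_P}-\frac{|P|}{4\pi t}\Big)dt=\frac1{|\Gamma|}\sum_g\epsilon_g\int_S\sum_{c:\,gx\to x}\Phi_c\,dx.\tag8$$

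By (1), the left side is $-Z'(\kappa)/2\kappa$ plus a linear combination of $\kappa^{-1}$ and $\kappa^{-2}$.

Fix $g$ and $R$. By (6), inserting $\chi(L_c-R)$ on the right causes an error $O(e^{-R\kappa})$. Only finitely many combinatorial types of chains remain.

Take a positively oriented Euclidean chart at $x$, and transport it by $g$ to $gx$. In these charts let $\theta$ and $\theta'$ be the directions of the last and first legs of $c$. Put $\psi=\theta'-\theta$.

The conditions that a chain of a given type exists, that one of its angles is $\pm\pi$, or that $\psi\in2\pi\mathbb Z$, are semialgebraic in $x$. So we can cut $S$ into finitely many semialgebraic cells on which each chain varies smoothly. On each cell, $\psi$ and each junction angle either avoid the poles of their kernels ($B$ and $D_\alpha$ respectively) or are constant. We include the cone points and the fixed set of $\iota$ in the cell boundaries.

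On a cell, $\psi\in2\pi\mathbb Z$ is possible only if $s=1$ and $c$ has no junctions. In all other cases this condition puts $x$ on a saddle connection or on the axis of a glide reflection. Call the exceptional chains *cylinder chains*. They have constant length $L$ and contribute constant multiples of $K_0(\kappa L)$ to (8).

**Step 2: a primitive.** Put $\zeta=\theta+iy_k$ and $\zeta'=\theta'+isy_0$. Both endpoints now move with $x$. By (I2), $\nabla_x$ multiplies the integrand of (5) by

$$\kappa\big(\mathbf e(\zeta')-\mathbf e(\zeta)\big)=2\kappa\sin\tfrac{\zeta'-\zeta}2\;\mathbf n\big(\tfrac{\zeta+\zeta'}2\big).$$

For a chain that is not a cylinder chain, define a vector field $J_c$ by inserting

$$\kappa^{-1}B(\zeta'-\zeta)\,\mathbf n\big(\tfrac{\zeta+\zeta'}2\big)$$

into (5). This factor is $2\pi$-periodic in each variable, and $\operatorname{div}J_c=\Phi_c$. For cylinder chains put $J_c=0$.

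Each component of $J_c$ is a combination of two cyclic integrals. They have one extra junction, with kernel $B$ and angle $\psi$, and their end legs carry weights $e^{\pm y/2}$. We take the extra junction as the base index.

For $s=1$ the multipliers satisfy (4) uniformly on each cell. Indeed, $\psi+\sum\varphi_j$ is constant on the cell, and $\psi$ lies strictly between two poles. So the sum of the distances from these angles to the next poles on their right is a positive constant. The same holds on the left. By (2), at each $x$ some multiplier decays at a uniform rate at $+\infty$, and some multiplier does so at $-\infty$. This gives (4).

By (I3), for either sign of $s$,

$$|J_c|\le C\kappa^Ce^{-\kappa L_c}(1+\ell_0^{-1/2})(1+\ell_k^{-1/2}).\tag9$$

Also by (I3), limits at the edges of a cell may be taken inside the integral.

Remove discs of radius $r$ about the cone points. Apply the divergence theorem to $J=\sum\chi(L_c-R)J_c$ on each cell. By (9), the terms containing $\chi'$ contribute $O(\kappa^Ce^{-R\kappa})$. It remains to find the jumps of $J$ across the edges and its flux through the small circles.

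**Step 3: jumps.** Let $x$ lie on an edge; finitely many points may be ignored. Group the chains on each side according to their limit $c_0$ at $x$.

If the limit has length zero, then $g=\iota$, $x=\iota x$ and $\psi=\pi$. The jump is a constant multiple of $\kappa^{-1}$. From now on let $c_0$ have positive length.

If $\psi(c_0)\notin2\pi\mathbb Z$, Lemma 2 shows that the group has the same limit from both sides. There is no jump.

Suppose $\psi(c_0)=0$ and $c_0$ has no junctions. For $s=1$, the nearby chains are cylinder chains and there is no jump. For $s=-1$, the multiplier of $B$ jumps by $2\pi$. This gives a constant multiple of $\kappa^{-1}e^{-\kappa L}$.

Finally, suppose $\psi(c_0)=0$ and $c_0$ has a junction. Then $c_0$ is a closed $g$-chain $\bar c=(\sigma_1,\dots,\sigma_k)$, opened at a point of $\sigma_1$. The edge runs along $g\sigma_1$. Nearby chains, other than cylinder chains, have $\psi>0$ on the right of the edge and $\psi<0$ on its left.

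Let $m^B_{\pm0}$ be the two limiting multipliers of $B$. Since $B$ is odd, $m^B_{\pm0}(\xi)+m^B_{\pm0}(-\xi)=\pm2\pi$. So the finite part of $\int m^B_{\pm0}$ is zero. The value $J_c=0$ for a cylinder chain therefore agrees with the cyclic integral formed with either multiplier.

By Lemma 2 and (I1), the right and left limits of the group are the cyclic integrals for $c_0$ formed with $m^B_{+0}$ and $m^B_{-0}$. The outward normal of the right side is $\mathbf n(\theta)$. The normal component carries the weight $\cosh\frac{y_k+sy_0}2$. This is even, so we may move the base index to a true junction.

Since $m^B_{+0}-m^B_{-0}=2\pi$, subtracting the two limits sets $y_k=sy_0$ and merges the end legs. The normal jump is therefore $(2\kappa)^{-1}$ times the integral $I_{\bar c}$ with $\cosh y$ inserted on $\sigma_1$. It is constant along the edge.

Now integrate along $\sigma_1$, and use $\ell\cosh y\,E_\ell=-\partial_\kappa E_\ell$. Averaging over rotations of $\bar c$ shows that these jumps contribute

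$$-\frac1{2\kappa}\sum_{\bar c}\chi(L_{\bar c}-R)\,\frac{I'_{\bar c}(\kappa)}{k(\bar c)}.$$

**Step 4: small circles.** Let $r\to0$, and consider first the chains whose length does not tend to zero. If at most one end leg shrinks, the flux is $O(r^{1/2})$ by (9).

If both end legs shrink, they are radii and there are at least two junctions. The multipliers then depend only on the polar angle of $x$. After translation by $\pm\log r$, the functions $r^{1/2}e^{\pm y/2}E_r(y)$ converge in $\|\cdot\|_*$. The translations produce oscillating factors on the right of (3). The two frequency differences involved are linearly independent, because there is a third leg. By the Riemann–Lebesgue lemma, $rJ_c\to0$ for almost every polar angle. By (9) and dominated convergence, the flux tends to zero.

The remaining chains lie in a standard cone. By scaling, their total flux has the form $\kappa^{-2}f(\kappa r)$. It converges as $r\to0$, because all other terms in the divergence theorem do. Its limit is therefore a constant multiple of $\kappa^{-2}$.

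**Step 5: conclusion.** Terms with $R<L\le R+1$ can be absorbed in the error. The multiples of $\kappa^{-1}$ and $\kappa^{-2}$ on the two sides of (8) must cancel, since all other terms decay exponentially. Multiply by $2\kappa$ and integrate from $\kappa$ to $\infty$. This gives the stated expansion. ∎

## 5. Continuation to another sheet

### 5.1 Each $Z_L$ is a spectral invariant

Choose small real numbers $\tau_j$, with $\tau_{k+1}=s\tau_1$, such that $\tau_{j+1}-\tau_j$ moves each angle lying at a pole to its prescribed side. By (I2),

$$I_c(\kappa)=i^{-k}\int\prod_{j=1}^ke^{-\kappa\ell_j\cos\zeta_j}\,D_{\alpha_j}(\varphi_j+\zeta_{j+1}-\zeta_j)\,d\zeta,\qquad\zeta_{k+1}=s\zeta_1,\tag{10}$$

where $\zeta_j\in\tau_j+i\mathbb R$. No pole lies on this contour.

Such $\tau_j$ exist unless $s=1$ and the angles are all $\pi$, or all $-\pi$. In that case use

$$m_1\cdots m_k=m_k+\sum_{j<k}(m_j-1)\,m_{j+1}\cdots m_k.\tag{11}$$

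By (I1), the first term gives a constant multiple of $K_0(\kappa L_c)$. Every other term has one lit factor and at least one shadow factor. It therefore has the form (10), with the first $j$ legs merged. For $k=2$ no legs are merged and the integrand is unchanged.

**Lemma 5.** *Each $Z_L$ extends holomorphically to the Riemann surface of $\log\kappa$. Isospectral surfaces have the same $Z_L$ for every $L$.*

*Proof.* Deform all the contours in (10) simultaneously to

$$\zeta_j=\tau_j+u(y_j)+iy_j,$$

where $u$ is odd and Lipschitz, with a finite limit $\beta$ at $+\infty$. The argument of a factor $D_{\alpha_j}$ is real only when $y_{j+1}=y_j$, and its value there does not depend on $u$. So no pole is crossed. The integral converges when $|\arg\kappa-\beta|<\pi/2-\max|\tau_j|$. Varying $\beta$ gives the continuation.

Next we show that $e^{\kappa L}Z_L(\kappa)$ is polynomially bounded for large $|\kappa|$ in $|\arg\kappa|\le3\pi/4$. For $|\arg\kappa|\le\pi/4$, take $u=0$. For $\pi/4\le\pm\arg\kappa\le3\pi/4$, take $u=\pm\arctan(\sinh y)$, so that $\cos(u+iy)=1\mp i\tanh y\sinh y$. In each case

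$$\operatorname{Re}\big[\kappa(\cos(u+iy)-1)\big]\ge c|\kappa|(\cosh y-1).$$

Replace $\tau_j$ by $\tau_j/|\kappa|$. These shifts change the exponents by $O(\cosh y_j)$, and each factor $D_{\alpha_j}$ is $O(|\kappa|)$. The bound follows. For the Bessel terms it is classical.

Now suppose two isospectral surfaces have different functions $Z_L$, and take the least such $L$. Multiply the difference by $e^{\kappa L}$. The result is polynomially bounded in the sector, and by Proposition 4 it decays exponentially on the positive axis.

Divide it by a power of $\kappa$, and substitute $\kappa=\kappa_1+w^{3/2}$ with $\kappa_1$ large. We obtain a bounded holomorphic function on $\operatorname{Re}w>0$ that decays faster than every exponential on the positive axis. By the Phragmén–Lindelöf theorem it vanishes, which is a contradiction. ∎

### 5.2 Positivity

**Lemma 6.** *Let $\kappa=\lambda e^{3\pi i/2}$ with $\lambda\to+\infty$, and let $c$ be a closed chain.*

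*(a) If $s=-1$, or if some leg is longer than $L_c/2$, then $I_c=o(\lambda)$.*

*(b) If $s=1$ and $c=(\sigma_1,\sigma_2)$ with $|\sigma_1|=|\sigma_2|=\ell$, then $I_c/\lambda$ has a nonnegative limit. The limit is $2\ell/\pi$ when $\sigma_2$ is the reverse of $\sigma_1$.*

*Proof.* On this ray $K_0(\kappa L)=O(\lambda^{-1/2})$. Merging legs preserves the hypothesis of (a). So by (11) it suffices to treat integrals of the form (10), with small fixed $\tau_j$.

Take $\beta=5\pi/4$. Let $u(y)=\lambda y$ for $|y|\le\beta/\lambda$, and $u(y)=\beta\operatorname{sgn}y$ otherwise. Each contour consists of two vertical rays and a middle part

$$\zeta_j=\tau_j+t_j(1+i/\lambda),\qquad|t_j|\le\beta.$$

The exponential factors are $e^{i\lambda\ell_j\cos\zeta_j}$. They are bounded on the middle part, and are at most $e^{-c\lambda|\sinh y_j|}$ on the rays.

Since $u$ has Lipschitz constant $\lambda$, the arguments of the factors $D$ stay at distance at least $c/\lambda$ from the poles. So each $D$ is $O(\lambda)$. The integral of one factor $|D|$ in one of its two variables, weighted by the modulus of that variable's exponential, is $O(\log\lambda)$.

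Consider the region where some $\zeta_j$ lies on a ray. Bound one factor $D$ by $C\lambda$, which opens the cycle into a path. Integrate the other variables successively from the ends of the path. Finally integrate $\zeta_j$, which gives $O(1/\lambda)$. This region therefore contributes $O(\log^{k-1}\lambda)$, and we may restrict to the middle parts.

If $s=-1$, the $k$ differences $t_{j+1}-t_j$ are coordinates, and the integral is $O(\log^k\lambda)$.

If $s=1$, write $t_j=t+w_j$ with $w_1=0$. The factors $D$ depend only on $w$, and $\int\prod|D|\,dw=O(\lambda\log^{k-1}\lambda)$. The product of the exponentials is

$$a_\lambda(t,w)\exp\big(i\lambda\operatorname{Re}(e^{it}W)\big),\qquad W=\sum_j\ell_je^{i(\tau_j+w_j)},$$

where $a_\lambda$ and $\partial_ta_\lambda$ are uniformly bounded. By van der Corput's lemma, the $t$-integral is $O(\lambda^{-1/2})$ wherever $|W|$ is bounded below. Such a region contributes $O(\lambda^{1/2}\log^{k-1}\lambda)$. If one leg is longer than $L_c/2$, then $|W|$ is bounded below everywhere. This proves (a).

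For (b), put $z=\zeta_2-\zeta_1$. Then $|W|=2\ell|\cos(\frac12\operatorname{Re}z)|$ and $|\operatorname{Re}z|\le 2\beta+|\tau_2-\tau_1|<3\pi$. So only small neighbourhoods of $\operatorname{Re}z=\pm\pi$ matter. There

$$D_{\alpha_1}(\varphi_1+z)\,D_{\alpha_2}(\varphi_2-z)=\frac{c_\pm}{(z\mp\pi)^2}+O\big(|z\mp\pi|^{-1}\big),$$

and the remainder contributes $O(\log\lambda)$.

Near $\pi$, write $z=\pi+\eta/\lambda$. As $\lambda\to\infty$ with $\operatorname{Re}\eta$ fixed, $\operatorname{Im}\eta$ tends to $w_0=\pi-\tau_2+\tau_1>0$. Also $\lambda(\cos\zeta_1+\cos\zeta_2)\to\eta\sin(t+\tau_1)$. By dominated convergence, $\lambda^{-1}$ times the contribution of the double pole tends to

$$-c_+\int_{-\beta}^{\beta-w_0}\int_{\operatorname{Im}\eta=w_0}\frac{e^{i\ell\eta\sin(t+\tau_1)}}{\eta^2}\,d\eta\,dt=2\pi\ell c_+\int_{-\beta}^{\beta-w_0}\max\big(0,-\sin(t+\tau_1)\big)\,dt=4\pi\ell c_+.$$

Symmetrically, $z=-\pi$ contributes $4\pi\ell c_-$. Thus $I_c/\lambda\to4\pi\ell(c_++c_-)$.

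The residues of $D_\alpha$ give

$$c_\pm=\frac1{4\pi^2}\big(\mathbf 1_{\varphi_1\equiv0}-\mathbf 1_{\varphi_1\equiv\mp2\pi}\big)\big(\mathbf 1_{\varphi_2\equiv0}-\mathbf 1_{\varphi_2\equiv\pm2\pi}\big).$$

Each of the conditions $\varphi_1\equiv0$ and $\varphi_2\equiv0$ says that $\sigma_2$ is the reverse of $\sigma_1$. If this holds, both brackets equal $1$, because the junctions are diffractive. Otherwise both brackets are nonpositive. This proves (b). ∎

## 6. Proofs of Theorems C and A

**Proof of Theorem C.** On the ray of Lemma 6, the first two terms of (7) are $O(\lambda^{1/2})$.

Let $\ell\in\Lambda(Q)$, and suppose $2\ell$ is not a sum of elements of $\Lambda(Q)\cap(0,\ell)$. Then $\ell$ is not such a sum either. So every closed chain of $Q$ of length $2\ell$ either has a leg longer than $\ell$, or consists of two legs of length $\ell$. A saddle connection of length $\ell$ followed by its reverse is one of these chains. Since $\epsilon_1=1$, Lemma 6 gives

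$$\lim_{\lambda\to\infty}\lambda^{-1}Z_{2\ell}(\lambda e^{3\pi i/2})>0.$$

By Lemma 5 the same holds for $P$. By Lemma 6(a), $P$ has a closed chain of length $2\ell$ with no leg longer than $\ell$. This proves the main assertion.

Statement 1 follows by induction on $j$. By symmetry it gives the invariance of the spans, and hence of $\ell_{\min}$. If $\ell<\frac32\ell_{\min}$, a sum as in the main assertion has at most two terms. Both must then equal $\ell$, so $\ell\in\Lambda(P)$. ∎

**Proof of Theorem A.** Fix $P$, and suppose first that $\Lambda(P)\ne\emptyset$. By (1) and Theorem C, every $Q$ isospectral to $P$ has the same area, the same $a_0$ and the same $\ell_{\min}$. So Lemma 1 applies to all of them with the same constants.

If $\ell\in\Lambda(Q)\cap(0,R]$, Theorem C shows that

$$2^N\ell\ \text{ is a sum of at most }2^NR/\ell_{\min}\text{ elements of }\Lambda(P)\cap(0,R].\tag{12}$$

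So $\ell$ lies in a finite set depending only on $P$. By Lemma 1(a), $Q$ is glued from at most $N$ triangles taken from a finite list. There are finitely many such surfaces.

If $\Lambda(P)=\emptyset$, then $\Lambda(Q)=\emptyset$, and $Q$ is the quotient of the plane by a crystallographic group. The coefficients $A_L$ determine the set of lengths in its translation lattice. The covolume of this lattice is at most $12|P|$. So for a reduced basis $v,w$, the lengths $|v|,|w|,|v-w|$ lie in a finite set, and finitely many lattices occur up to isometry. Each lattice belongs to finitely many crystallographic groups, up to conjugation by translations. ∎

## 7. Proof of Theorem B

Write $P(x)$ for the polygon with vertices $x\in\mathcal P_n$. The space $\mathcal P_n$ is connected: flatten an ear of a triangulation and use induction on $n$.

Let $\mathcal F$ be the class of polyhedral surfaces without interior cone points. It contains all polygonal domains. Let $\mathcal E$ be the set of $x$ for which some $Q\in\mathcal F$ is isospectral to $P(x)$ but not isometric to it.

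Call a subset of a ball *thin* if it lies in the zero set of a nonzero real-analytic function on the ball. Such zero sets are closed, nowhere dense and null. So it suffices to prove that $\mathcal E$ is thin near every point.

**Step 1: finitely many analytic families.** Fix $x_0$. For $x$ near $x_0$, the polygons $P(x)$ have a common, uniformly nondegenerate triangulation by diagonals. We ignore the thin set where $\Lambda(P(x))=\emptyset$. Lemma 1 and (12) then apply with uniform constants to all surfaces isospectral to any of these $P(x)$.

A saddle connection of $P(x)$ of length at most $R$ crosses boundedly many triangles. By unfolding, its length is $|z(x)|$, where $z$ belongs to a finite list of $\mathbb R^2$-valued rational functions that are regular at $x_0$.

Hence every surface isospectral to $P(x)$ arises from one of finitely many *templates*. A template consists of a gluing pattern of triangles, with squared side lengths given by fixed polynomials in the functions $|z(x)|$. Whenever a template is used at $x$, its triangles are uniformly nondegenerate, and the $|z(x)|$ occurring in it are at least $\delta$.

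These are closed conditions. Discard the templates that violate them at $x_0$, and shrink to a small ball $\Omega$ about $x_0$. Each remaining template defines a family $Q(x)$ on all of $\Omega$. Its side lengths are real-analytic and algebraic in $x$.

**Step 2: a dichotomy.** For each family $Q(x)$, each of the following conditions holds either on all of $\Omega$ or only on a thin set.

- *$Q(x)\in\mathcal F$.* This is a finite set of equations on angle sums.
- *$Q(x)$ is isometric to $P(x)$.* This means that $Q(x)$ is a disc in $\mathcal F$ whose boundary angles and arc lengths match those of $P(x)$. There are finitely many possible matchings, and each is a set of analytic equations.
- *$Q(x)$ is isospectral to $P(x)$.* Pull back by piecewise affine maps. On a fixed Sobolev space, $(\Delta+1)^{-1}$ becomes an analytic family of Hilbert–Schmidt operators. So the traces $\operatorname{Tr}(\Delta+1)^{-j}$, $j\ge2$, are analytic in $x$, and they determine the spectrum. (Compare [CD].)

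It follows that near every point either $\mathcal E$ or its complement is thin. These two alternatives are open and mutually exclusive. By connectedness, it suffices to prove the first one at a single point.

**Step 3: the regular polygon.** Let $P(x_0)$ be the regular $n$-gon of side $1$. Let $Q(x)\in\mathcal F$ be one of our families, isospectral to $P(x)$ throughout $\Omega$. We must show that $Q(x)$ is isometric to $P(x)$.

*Angles.* Let $\theta_1,\dots,\theta_n$ be the angles of $P(x)$, and let $\theta_j'$ be the boundary angles of $Q(x)$. By Gauss–Bonnet, $\sum\theta_i$ and $\sum\theta'_j$ are constant. So equality of $a_0$ gives

$$\sum_j\frac1{\theta'_j}-\sum_i\frac1{\theta_i}=\text{constant}.\tag{13}$$

We use Ax's theorem [Ax]: if analytic functions $f_1,\dots,f_r$ are $\mathbb Q$-linearly independent modulo constants, then

$$\operatorname{trdeg}_{\mathbb C}\mathbb C(f_1,\dots,f_r,e^{f_1},\dots,e^{f_r})\ge r+\operatorname{rank}(\partial f/\partial x).$$

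Choose among the angles a basis of their $\mathbb Q$-span modulo constants, and apply the theorem to $\sqrt{-1}$ times this basis. The exponentials are algebraic in $x$, so their transcendence degree equals the rank. Hence the basis is algebraically independent.

Thus (13) is an identity of rational functions, with denominators affine in independent variables. The $\theta_i$ are nonconstant and pairwise nonproportional. Comparing poles gives, for each $i$,

$$\sum_{j:\ \theta'_j/\theta_i\text{ is constant}}\theta_i/\theta_j'=1.\tag{14}$$

In particular, $Q$ has at least $n$ nonconstant angles.

From now on take $x$ near $x_0$ and outside a thin set, so that every corner of $P(x)$ or $Q(x)$ with nonconstant angle is diffractive. The sides of $P(x)$ have length $1+o(1)$ as $x\to x_0$. All its other saddle connections have length at least $\sqrt2-o(1)$. This is clear for diagonals, and a path with a reflection has two end pieces of length at least $\sqrt3/2-o(1)$. By Theorem C, $\ell_{\min}(Q(x))=1+o(1)$.

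The disjoint balls of Section 2 show that each diffractive corner of $Q(x)$ uses boundary length $\ell_{\min}$. Since $|\partial Q(x)|=n+o(1)$, there are at most $n$ such corners. So there are exactly $n$, and by (14) their angles are $\theta_1,\dots,\theta_n$ in some order.

All other boundary angles have the form $\pi/m$. Equality of $a_0$ gives $\sum(m-1/m)=0$, so they all equal $\pi$. By Gauss–Bonnet, $Q(x)$ is a disc. It is therefore a convex $n$-gon.

*Sides.* The sides of $Q(x)$ are at least $1-o(1)$ and have total length $n+o(1)$. So $Q(x)$ is also nearly regular. For both polygons, the set of side lengths is $\Lambda\cap(0,1.2)$, which is a spectral invariant by Theorem C. Outside a thin set, the sides $\ell_1,\dots,\ell_n$ of $P(x)$ are distinct. By analyticity, the sides of $Q(x)$ are $\ell_1,\dots,\ell_n$ in a fixed order.

*Order.* Let $u_i$ and $u_i'$ be the unit directions of the sides of length $\ell_i$ in $P(x)$ and $Q(x)$. We may assume that no two of the $u_i$ are parallel. Vary the $\ell_i$ while keeping the $u_i$ fixed. The angles of $Q$ do not change, so we may keep the $u'_i$ fixed too.

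Thus $\sum\ell_iu_i=0$ implies $\sum\ell_iu_i'=0$. Hence $u_i'=Tu_i$ for a linear map $T$. This map preserves the lengths of three pairwise nonparallel vectors, so it is orthogonal. A convex polygon is determined up to congruence by its set of edge vectors. Therefore $Q(x)$ is congruent to $P(x)$.

This holds on a set that is not thin, so by Step 2 it holds throughout $\Omega$. Hence $\mathcal E$ is thin near $x_0$, and therefore near every point. ∎
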